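\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=25truemm]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\scrO}{\mathscr{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\mathrm{GL}}
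\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\rig}{/\!\!/}
\newcommand{\lto}{\longrightarrow}

\title{\bf Weak approximation for homogeneous spaces\\
over curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colliot-Th\'el\`ene and Gille proved that homogeneous spaces of connected linear algebraic groups satisfy weak approximation over the function field of a complex curve. We prove the corresponding statement over the function field $K$ of a curve over an algebraically closed field of characteristic $p>0$, for reductive groups and for groups defined over the constant field. There is no restriction on $p$, on the places, or on the stabilizers, which may be disconnected and non-reduced. This solves the Grunwald problem over $K$ for all affine group schemes of finite type. In particular, every finite embedding problem over $K$ has a proper solution with arbitrarily prescribed local solutions at finitely many places.
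\end{abstract}

\section{Introduction}

\subsection{Weak approximation and the Grunwald problem}

Let $K$ be the function field of a curve over an algebraically closed field $k$. A smooth $K$-variety $X$ satisfies \textit{weak approximation} if $X(K)$ is dense in $\prod_{v\in S}X(K_v)$ for every finite set $S$ of places. In geometric terms, a model of $X$ over the curve has rational sections with prescribed jets at finitely many points. Hassett and Tschinkel \cite{ht06} conjectured this for rationally connected varieties in characteristic $0$, and proved it at places of good reduction. We refer to \cite{tz19}\cite{dgx26} for further results in characteristic $0$, and to \cite{stz} for results in characteristic $p$ at places where a tame base change gives a smooth separably rationally connected fiber. For homogeneous spaces, all places were treated from the start.

\begin{thm}(Colliot-Th\'el\`ene--Gille, cf.~\cite{ctg04})\label{thm:CTG}
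If $k$ has characteristic $0$, then every homogeneous space of a connected linear algebraic $K$-group satisfies weak approximation.
\end{thm}

The content of the theorem lies in the stabilizer. If $G$ is a closed subgroup scheme of $\GL_n$, then $H^1(L,G)$ is the set of $\GL_n(L)$-orbits in $(\GL_n/G)(L)$ for every field $L\supseteq K$. Thus weak approximation for $\GL_n/G$ is the \textit{Grunwald problem} for $G$, which asks whether
\begin{equation}\label{eq:grunwald}
H^1(K,G)\lto\prod_{v\in S}H^1(K_v,G)
\end{equation}
has dense image. In characteristic $0$, Steinberg's theorem disposes of connected groups, and finite groups are handled by Riemann's existence theorem.

In characteristic $p>0$, both tools are inadequate. The groups $\Gal(K_v)$ are no longer procyclic, and Riemann's existence theorem is not available. What survives of it is the following.

\begin{thm}(Harbater, Pop, cf.~\cite{ha95}\cite{pop95})\label{thm:HP}
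The group $\Gal(K)$ is free profinite of infinite rank. In particular, every finite embedding problem over $K$ has a proper solution.
\end{thm}

This does not tell us how the decomposition groups lie in $\Gal(K)$. Local conditions have been imposed in special situations, for instance when the kernel is a $p$-group \cite{ha00}, or when the problem is split and the solution is required to split completely at given places \cite[\S4]{hs09}.

A second difficulty is that $K$ is imperfect and $G$ need not be reduced. Connected groups then have a lot of local cohomology, as $H^1(K_v,\alpha_p)=K_v/K_v^p$ shows. Solvable finite local group schemes can be studied through the flat cohomology of their abelian subquotients; Otabe \cite{ot21} solved embedding problems with such kernels over affine and twisted curves in this way. This does not reach, say, the group scheme attached to a non-abelian simple restricted Lie algebra. The deformation theory of rational curves does not apply directly either, because $\GL_n\to\GL_n/G$ is inseparable, and we know neither that $\GL_n/G$ is separably rationally connected nor that it has a smooth compactification.

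\begin{ques}\label{ques}
Let $k$ have characteristic $p>0$. Does the map (\ref{eq:grunwald}) have dense image for every affine $K$-group scheme $G$ of finite type? Does Theorem \ref{thm:CTG} hold for homogeneous spaces of reductive groups with arbitrary stabilizers?
\end{ques}

\subsection{Main theorem}

From now on, $k$ has characteristic $p>0$. We answer Question \ref{ques} affirmatively. It is convenient to state the result for gerbes, whose $K_v$-points carry a natural topology (cf.~\S\ref{subsec:top}).

\begin{thm}(cf.~\S\ref{sec:main})\label{thm:main}
Let $\calG$ be an affine gerbe of finite type over $K$. Then $\calG(K)$ is nonempty, and its image in $\prod_{v\in S}\calG(K_v)$ is dense for every finite set $S$ of places.
\end{thm}

\begin{cor}\label{cor:homog}
Let $H$ be an extension of a connected reductive $K$-group by a split unipotent $K$-group; for example, any smooth connected affine group defined over $k$. Then every homogeneous space of $H$ has a $K$-point and satisfies weak approximation.
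\end{cor}

\begin{cor}\label{cor:grunwald}
For every affine $K$-group scheme $G$ of finite type, the map (\ref{eq:grunwald}) has dense image. If $G$ is smooth, it is surjective.
\end{cor}

For finite groups, we obtain a refinement of the second assertion of Theorem \ref{thm:HP} with no condition on the ramification.

\begin{cor}\label{cor:EP}
Let $1\to G'\to G\to G''\to1$ be an exact sequence of finite groups and $\overline\phi:\Gal(K)\twoheadrightarrow G''$ a surjection. Let $S$ be a finite set of places, and for each $v\in S$ let $\phi_v:\Gal(K_v)\to G$ be a lifting of $\overline\phi|_{\Gal(K_v)}$. Then $\overline\phi$ has a surjective lifting $\phi:\Gal(K)\twoheadrightarrow G$ such that $\phi|_{\Gal(K_v)}$ is $G'$-conjugate to $\phi_v$ for every $v\in S$.
\end{cor}

\begin{rem}~
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item Density cannot be replaced by surjectivity for non-smooth $G$, since $K/K^p\to K_v/K_v^p$ is not surjective.
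\item Corollary \ref{cor:homog} needs some condition on $H$. For $p$ odd and $K=k(t)$, Rosenlicht's smooth connected group $\{y^p-y=tx^p\}$ has only $p$ rational points, so it fails weak approximation.
\end{enumerate}
\end{rem}

The proof has two main cases. The first is that of gerbes of height one. A rational point of such a gerbe is a connection with vanishing $p$-curvature. We allow arbitrary connections, which form an affine space, and then correct each connection by an additive polynomial in its own $p$-curvature. The equation for the correction is additive, whatever the Lie algebra is. The commutative algebra generated by the $p$-curvature is a familiar tool in the classification of connections \cite{vdp95}\cite{cz15}. Here we use it in a family, which remains smooth where the $p$-curvature vanishes.

The second case is that of finite \'etale gerbes. We prove that any two points of such a gerbe over $k((t))$ are $R$-equivalent, and we turn a local $R$-equivalence into a modification of a global point by patching. The local statement rests on Sylow theory and on the semistable reduction of a cover in characteristic $0$, a method which goes back to Raynaud's proof of Abhyankar's conjecture \cite{ra94}. A link between local $R$-equivalence and weak approximation was found, for proper varieties, by Roth and Starr \cite{rs09}.

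The paper is arranged as follows. In \S\ref{sec:prelim}, we collect known facts on stacks and gerbes. In \S\ref{sec:conn}, we treat connected gerbes, and in \S\ref{sec:etale}, finite \'etale gerbes. These two sections are independent of each other. In \S\ref{sec:main}, we deduce the theorem and its corollaries.

\section*{Notation}

We fix an algebraically closed field $k$ of characteristic $p>0$ and a smooth projective connected curve $C$ over $k$, and put $K=k(C)$. A \textit{place} is a closed point $v$ of $C$, and $K_v$ is the completion at $v$. We write $\Gal(L)$ for the absolute Galois group of a field $L$; homomorphisms of profinite groups are continuous. Torsors and gerbes are taken in the fppf topology.

Algebraic stacks are of finite type over a field and have affine diagonal. An \textit{affine gerbe} over a field $L$ is such a stack $\calG$ with $\calG_{\overline L}\simeq\cB G$ for an affine group scheme $G$ over $\overline L$, which we call the \textit{group} of $\calG$. We say that $\calG$ is \textit{finite \'etale}, \textit{local} (finite and connected), \textit{of height one} (killed by Frobenius) or \textit{connected} if its group is so. A \textit{homogeneous space} of a smooth affine $L$-group $H$ is an $L$-scheme $X$ with an $H$-action such that $X_{\overline L}\simeq H_{\overline L}/G$ for some closed subgroup scheme $G$.

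For a stack $\calX$ over $K$, let $\Fr^n:\calX\to\calX^{(n)}$ be the $n$th relative Frobenius morphism. For a field $L\supseteq K$ we have $\calX^{(n)}(L)=\calX(L^{1/p^n})$, and under this identification $\Fr^n$ is the base change $\calX(L)\to\calX(L^{1/p^n})$.

\section{Approximation on algebraic stacks}\label{sec:prelim}

\subsection{The fibration method}\label{subsec:top}

Let $\calX$ be an algebraic stack over $K$. Following Moret-Bailly \cite[\S2]{mb01}, a set of isomorphism classes in $\calX(K_v)$ is \textit{open} if its inverse image in $Y(K_v)$ is open for every morphism $Y\to\calX_{K_v}$ from a $K_v$-scheme of finite type. Morphisms of stacks induce continuous maps, and smooth morphisms induce open maps (cf.~\cite[Corollary 2.7 and Proposition 2.9]{ce15}). If $\calG$ is an affine gerbe with smooth group, then every section $\Spec K_v\to\calG_{K_v}$ is smooth, so $\calG(K_v)$ is discrete.

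\begin{definition}
We say that $\calX$ \textit{satisfies (WA)} if $\calX(K)\neq\emptyset$ and the image of $\calX(K)$ in $\prod_{v\in S}\calX(K_v)$ is dense for every finite set $S$ of places.
\end{definition}

Nonempty open subschemes of affine spaces satisfy (WA).

\begin{lem}\label{lem:fib}
Let $f:\calY\to\calX$ be a morphism of algebraic stacks over $K$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $f$ is smooth, and if $\calX$ and the fibers of $f$ over all $K$-points satisfy (WA), then so does $\calY$.
\item If $\calY$ satisfies (WA) and $\calY(K_v)\to\calX(K_v)$ is essentially surjective for all $v$, then $\calX$ satisfies (WA).
\end{enumerate}
\end{lem}

\begin{proof}
(1) Clearly $\calY(K)\neq\emptyset$. Let $W_v\subseteq\calY(K_v)$ for $v\in S$ be nonempty open sets. The sets $f(W_v)$ are open, so some $x\in\calX(K)$ lies in all of them. The inverse image of each $W_v$ in $\calY_x(K_v)$ is then open and nonempty, and we apply (WA) to the fiber $\calY_x$. Assertion (2) follows from continuity.
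\end{proof}

\subsection{Gerbes and fields of dimension one}\label{subsec:gerbes}

A morphism of algebraic stacks which is a gerbe is smooth. In particular, an affine gerbe $\calG$ over $K$ has a point over a finite separable extension $K_1$, so that $\calG_{K_1}=\cB G$. Pushing forward a faithful representation of $G$ along $\calG_{K_1}\to\calG$, we obtain a nonzero vector bundle on $\calG$ on which the inertia acts faithfully. We call such a bundle \textit{faithful}. Its frame bundle becomes the quasi-projective scheme $\GL_n/G$ over $K_1$. It is therefore a scheme and a homogeneous space of $\GL_n$.

Let $N$ be the neutral component $G^0$ or the $n$th Frobenius kernel $G_n$. It descends to a flat normal subgroup of the inertia of $\calG$, so we can form the \textit{rigidification}
\begin{equation}\label{eq:rig}
\calG\lto\calG\rig N
\end{equation}
(cf.~\cite[Theorem A.1]{aov08}). The target is an affine gerbe with group $G/N$. The morphism is smooth, and its fibers over $K$-points are affine gerbes with group $N$.

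\begin{thm}\label{thm:classical}
Let $L$ be $K$ or $K_v$, and let $L^{\perf}$ be its perfect closure.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item (Tsen, Lang, Nagata, cf.~\cite{la52}\cite{na57}) Any $r$ forms of degree $d$ over $L$ in more than $rd$ variables have a nontrivial common zero in $L$.
\item (Steinberg, Borel--Springer, cf.~\cite[8.6]{bs68}) A connected reductive $L$-group $H$ is quasi-split, and $H^1(L,H)$ is trivial.
\item (Steinberg, Springer, cf.~\cite[III, \S\S2.3--2.4]{se94}) Every homogeneous space of a smooth connected affine group over $L^{\perf}$ has a rational point. In particular, every torsor under such a group is trivial.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:groups}
If $H$ is as in Corollary \ref{cor:homog}, then every $H$-torsor over $K$ satisfies (WA).
\end{lem}

\begin{proof}
By Theorem \ref{thm:classical}(2), the torsor is trivial. A torus $T$ is the quotient of a quasi-trivial torus $T'$ by a subtorus. By the same theorem $T'(K_v)\to T(K_v)$ is surjective, so $T$ satisfies (WA). A quasi-split reductive group has a dense open subscheme, the big cell, which is the product of a torus and an affine space. The $K_v$-points of the big cell are dense in those of the group. The general case follows from Lemma \ref{lem:fib}(1), applied to the map onto the reductive quotient.
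\end{proof}

\section{Connected gerbes}\label{sec:conn}

In this section, we fix $t\in K\setminus K^p$ and write $K'=K^{1/p}=K(s)$ with $s^p=t$. For a $K$-algebra $R$, we put $R'=R\otimes_KK'$ and let $\partial=d/ds$, an $R$-derivation of $R'$ with $\partial^p=0$. If $L$ is a separable algebraic extension of $K$ or of $K_v$, then $t\notin L^p$ and $L'=L^{1/p}$.

We use Jacobson's formula in the following form. If $\xi$ is an element of an associative $\F_p$-algebra and $a$ lies in a commutative subalgebra stable under $\ad\xi$, then
\begin{equation}\label{eq:jacobson}
(\xi+a)^p=\xi^p+a^p+(\ad\xi)^{p-1}(a).
\end{equation}

\subsection{An additive equation}

Let $R$ be a $K$-algebra and $W$ a finite free $R$-module with a $p$-linear endomorphism $\varphi$. We define a homomorphism of vector groups over $R$ by
\[
\Phi_W:W\otimes_RR'\lto W,\qquad w\otimes f\longmapsto\partial^{p-1}(f)\,w+f^p\,\varphi(w).
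\]
Here both $\partial^{p-1}(f)$ and $f^p$ lie in $R$. Explicitly,
\begin{equation}\label{eq:Phi}
\Phi_W\Bigl(\sum_{j=0}^{p-1}w_j\otimes s^j\Bigr)=-w_{p-1}+\sum_{j=0}^{p-1}t^j\varphi(w_j).
\end{equation}
By the Jacobian criterion, $\Phi_W$ is smooth. Let $U_W$ be its kernel, a smooth $R$-group scheme.

\begin{prop}\label{prop:additive}~
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $R$ is $K$ or $K_v$, then $\Phi_W$ is surjective on $R$-points.
\item If $R=K$, then $U_W$ satisfies (WA).
\end{enumerate}
\end{prop}

\begin{proof}
(1) The assertion is stable under extensions of pairs $(W,\varphi)$, so we may assume that $W$ has no nonzero proper $\varphi$-stable subspace. The span of $\varphi(W)$ is stable, hence either $\varphi=0$ or $\varphi(W)$ spans $W$. The first case is clear from (\ref{eq:Phi}). In the second case, let $e_1,\dots,e_r$ be a basis of $W$; then the $\varphi(e_i)$ also form a basis. For $b\in W$, consider the equation
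\[
\sum_jt^j\varphi(w_j)-z^{p-1}w_{p-1}-z^pb=0,\qquad w_j=\sum_iw_{ij}e_i.
\]
It consists of $r$ forms of degree $p$ in the $pr+1$ variables $w_{ij}$ and $z$, so it has a nontrivial solution by Theorem \ref{thm:classical}(1). If $z=0$, then $\sum_jt^jw_{ij}^p=0$ for all $i$, and all the $w_{ij}$ vanish because $t\notin R^p$. Thus we may normalize $z=1$, and $b$ is in the image.

(2) An exact sequence $0\to W_1\to W\to W_2\to0$ of pairs gives an exact sequence
\begin{equation}\label{eq:U}
0\lto U_{W_1}\lto U_W\lto U_{W_2}\lto0
\end{equation}
of smooth groups, and by (1) it remains exact on $K$-points and on $K_v$-points. By Lemma \ref{lem:fib}(1), we are reduced to the same two cases as before. If $\varphi=0$, then $U_W$ is a vector group.

Suppose that $\varphi(W)$ spans $W$. Then there is a finite Galois extension $M/K$ such that $W\otimes_KM$ has a basis of $\varphi$-fixed vectors (cf.~\cite[XXII, 1.1]{sga7}). The trace $W\otimes_KM\to W$ is surjective and commutes with $\varphi$. Hence $W$ is a quotient of a direct sum of copies of the $K$-vector space $M$, equipped with $\varphi(m)=m^p$. By (\ref{eq:U}) and Lemma \ref{lem:fib}(2), it is enough to treat this pair. The group $U_M$ is defined by the equation $\partial^{p-1}(f)+f^p=0$ for $f\in M'$.

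Let $L\supseteq K$ be a field with $t\notin L^p$, and let $f\in L'$. By (\ref{eq:jacobson}), the operator $\partial-f$ on the field $L'$ has $p$th power equal to the scalar $-(\partial^{p-1}(f)+f^p)$. This scalar vanishes if and only if $\partial-f$ has a nonzero kernel, that is, $f=\partial(u)/u$ for some $u\in L'^\times$. (This is the Jacobson--Cartier criterion.) We thus get a morphism
\[
\Res_{M'/K}\G_m\lto U_M,\qquad u\longmapsto\partial(u)/u.
\]
Applying the criterion to the factors of $M\otimes_KK_v$ shows that it is surjective on $K_v$-points. Its source is open in an affine space, and Lemma \ref{lem:fib}(2) applies.
\end{proof}

\subsection{Gerbes of height one}

Let $\calG$ be a gerbe of height one over $K$. We first describe its points by connections.

\begin{lem}\label{lem:connections}
There exist a nonzero finite dimensional $K'$-vector space $V$, a restricted Lie $K$-subalgebra $\fd\subseteq\End_K(V)$ and a surjective $K$-linear map $\varepsilon:\fd\to K$ with the following properties.
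\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item We have $[\xi,f]=\varepsilon(\xi)\partial(f)$ for $\xi\in\fd$ and $f\in K'$, and $\fg=\Ker\varepsilon$ is a $K'$-subspace of $\End_{K'}(V)$.
\item Let $N$ be the closed subscheme of the affine space $\fd$ defined by $\varepsilon(\xi)=1$ and $\xi^p=0$. There is a morphism $N\to\calG$ which is essentially surjective on $K_v$-points for every $v$.
\end{enumerate}
\end{lem}

\begin{proof}
The morphism $\Fr:\calG\to\calG^{(1)}$ is trivial on inertia groups, so it factors through $\Spec K$. This gives an object $x'\in\calG^{(1)}(K)=\calG(K')$ such that
\begin{equation}\label{eq:canonical}
y_{L^{1/p}}\simeq x'_{L^{1/p}}\qquad\text{for every field $L\supseteq K$ and every $y\in\calG(L)$.}
\end{equation}

The scheme $T=\Spec K'$ is an $\alpha_p$-torsor over $K$, the action being translation of $s$. For a $K$-algebra $R$, let $D(R)$ be the group of those automorphisms of $x'_{R'}$, in the total category of $\calG$, which lie over the translation of $T_R$ by an element of $\alpha_p(R)$. As a scheme over $\alpha_p$, the functor $D$ is the Weil restriction along $\alpha_p\times T\to\alpha_p$ of the scheme of isomorphisms between the two pullbacks of $x'$. Hence $D$ is an affine $K$-group scheme of finite type. The kernel of $D\to\alpha_p$ is $\Res_{K'/K}\underline{\mathrm{Aut}}(x')$.

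Let $V$ be the fiber at $x'$ of a faithful vector bundle on $\calG$. Then $D$ acts faithfully on $V$ by $K$-linear maps, semilinearly with respect to the action of $\alpha_p$ on $K'$. Put $\fd=\Lie D\subseteq\End_K(V)$. Let $\varepsilon$ be the differential of $D\to\alpha_p$, where $\Lie\alpha_p$ is identified with $K$ by means of the generator which acts on $K'$ as $\partial$. Then $\fg=\Lie\underline{\mathrm{Aut}}(x')$, and (i) holds.

Homomorphisms $\alpha_{p,R}\to D_R$ correspond to elements $\xi\in\fd\otimes_KR$ with $\xi^p=0$ (cf.~\cite[VII$_{\rm A}$, 7.2]{sga3}). Thus $N(R)$ is the set of homomorphic sections of $D_R\to\alpha_{p,R}$, that is, of $\alpha_p$-equivariant structures on $x'_{R'}$. Descent along the torsor $T_R\to\Spec R$ (cf.~\cite[Theorem 4.46]{vi05}) gives a morphism $N\to\calG$. Its essential image on $R$-points consists of all $y\in\calG(R)$ with $y_{R'}\simeq x'_{R'}$. By (\ref{eq:canonical}), this is the whole of $\calG(R)$ for $R=K_v$ and for $R=K^{\sep}$. This proves (ii). Since $\calG(K^{\sep})\neq\emptyset$, it also shows that $N\neq\emptyset$, so $\varepsilon$ is surjective.
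\end{proof}

\begin{prop}\label{prop:height one}
Every gerbe of height one over $K$ satisfies (WA).
\end{prop}

\begin{proof}
By Lemma \ref{lem:fib}(2), it suffices to prove (WA) for the scheme $N$ of Lemma \ref{lem:connections}. Let $A=\varepsilon^{-1}(1)$, an affine space over $K$ which contains $N$. Let $R=\scrO(A)$, and let $\xi\in\fd\otimes_KR$ be the universal element. Put
\[
\psi_i=\xi^{p^{i+1}}\qquad(i\ge0).
\]
Since $\partial^p=0$, these operators are $R'$-linear, so they lie in $\fg\otimes_KR$. They commute with each other and with $\xi$. As $R$ is Noetherian, there are $r\ge1$ and $c_0,\dots,c_{r-1}\in R$ such that
\[
\psi_r=c_0\psi_0+\cdots+c_{r-1}\psi_{r-1}.
\]
Let $W$ be the free $R$-module with basis $e_0,\dots,e_{r-1}$, and define a $p$-linear endomorphism by $\varphi(e_i)=e_{i+1}$ for $i<r-1$ and $\varphi(e_{r-1})=\sum c_ie_i$. Let
\[
\theta:W\otimes_RR'\lto\fg\otimes_KR
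\]
be the $R'$-linear map with $\theta(e_i)=\psi_i$. Then $\theta(\varphi(e_i))=\psi_{i+1}$ for $0\le i<r$.

Let $R_1$ be an $R$-algebra, and let $f=\sum e_i\otimes f_i$ with $f_i\in R_1'$. The algebra of operators generated by $R_1'$ and $\psi_0$ is commutative and stable under $\ad\xi$, and $[\xi,f_i\psi_i]=\partial(f_i)\psi_i$. Hence (\ref{eq:jacobson}) gives
\begin{equation}\label{eq:key}
(\xi+\theta(f))^p=\psi_0+\sum_if_i^p\,\psi_{i+1}+\sum_i\partial^{p-1}(f_i)\,\psi_i=\theta\bigl(e_0+\Phi_W(f)\bigr).
\end{equation}
Let $Z=\Phi_W^{-1}(-e_0)$, a smooth scheme over $A$. By (\ref{eq:key}), we have a morphism
\[
q:Z\lto N,\qquad(\xi,f)\longmapsto\xi+\theta(f).
\]

By Proposition \ref{prop:additive}, the fiber of $Z\to A$ over any $K$-point is a trivial torsor under a group satisfying (WA). So $Z$ satisfies (WA) by Lemma \ref{lem:fib}(1). It remains to see that $q$ is surjective on $K_v$-points. Let $\xi_v\in N(K_v)$, and regard it as a point of $A$. By Proposition \ref{prop:additive}(1), there is a point $(\xi_v,f)\in Z(K_v)$ above it. Since $\xi_v^p=0$, the map $\theta$ vanishes at $\xi_v$, and therefore $q(\xi_v,f)=\xi_v$.
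\end{proof}

\subsection{Arbitrary connected gerbes}

\begin{thm}\label{thm:connected}
Every connected affine gerbe $\calG$ over $K$ satisfies (WA).
\end{thm}

\begin{proof}
Let $G$ be the group of $\calG$. Suppose first that $G$ is finite. If $G\neq1$, then $G_1\neq1$, and the fibers of $\calG\to\calG\rig G_1$ have height one. So the assertion follows from Proposition \ref{prop:height one} and Lemma \ref{lem:fib}(1), by induction on the order of $G$.

Suppose next that $G$ is smooth. Let $S$ be a finite, possibly empty, set of places, and let $x_v\in\calG(K_v)$ for $v\in S$. Theorem \ref{thm:classical}(3), applied to the frame bundle of a faithful vector bundle, shows that $\calG(K^{\perf})\neq\emptyset$. By the same theorem, any two objects of $\calG(K_v^{\perf})$ are isomorphic. Hence for large $n$ there is an object $z\in\calG(K^{1/p^n})=\calG^{(n)}(K)$ with $\Fr^n(x_v)\simeq z_{K_v}$ for all $v\in S$. Let $\calH$ be the fiber of $\Fr^n:\calG\to\calG^{(n)}$ over $z$. Since $\Fr^n:G\to G^{(n)}$ is faithfully flat, $\calH$ is a local gerbe over $K$, with group $G_n$. As $\calG(K_v)$ is discrete, the inverse image of the class of $x_v$ in $\calH(K_v)$ is open, and it is nonempty by construction. By the first case, some $K$-point of $\calH$ lies in all these sets. Its image in $\calG(K)$ induces every $x_v$.

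In general, $G/G_n$ is smooth for large $n$ (cf.~\cite[VII$_{\rm A}$, 8.3]{sga3}), and we apply Lemma \ref{lem:fib}(1) to $\calG\to\calG\rig G_n$.
\end{proof}

\section{Finite \'etale gerbes}\label{sec:etale}

In \S\S\ref{subsec:R}--\ref{subsec:Rtrivial}, we work over $L=k((t))$. We put $\Gamma=\Gal(L)$ and denote by $P$ the wild inertia subgroup, so that $\Gamma/P=\varprojlim_{p\nmid m}\mu_m$, where $\mu_m=\mu_m(k)$. The profinite groups $\Gamma$ and $\Gamma/P$ are projective.

\subsection{$R$-equivalence and $p$-groups}\label{subsec:R}

A finite \'etale gerbe $\calG$ over $L$ is given by an extension of profinite groups
\begin{equation}\label{eq:ext}
1\lto G\lto E\lto\Gamma\lto1
\end{equation}
with $G$ finite. The isomorphism classes in $\calG(L)$ correspond to the $G$-conjugacy classes of sections $\Gamma\to E$. A homomorphism of extensions of $\Gamma$ induces a morphism of gerbes.

\begin{definition}
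Two objects $x,y\in\calG(L)$ are \textit{linked} if there are an open subscheme $U\subseteq\PP^1_L$, an object $z\in\calG(U)$ and distinct points $a,b\in U(L)$ with $z(a)\simeq x$ and $z(b)\simeq y$. The equivalence relation generated by links is called \textit{$R$-equivalence}. We say that $\calG$ is \textit{$R$-trivial} if $\calG(L)$ consists of one class.
\end{definition}

Isomorphic objects are linked by a constant family, and morphisms of gerbes preserve links.

\begin{lem}\label{lem:p-kernel}
Let $B\subseteq G$ be a $p$-subgroup which is normal in $E$, and let $\calG'$ be the gerbe given by $E/B$. If $\calG'$ is $R$-trivial, then so is $\calG$.
\end{lem}

\begin{proof}
Filtering $B$ by characteristic subgroups, we may assume that $B$ is elementary abelian. Since $\Gamma$ is projective, every object of $\calG'(L)$ lifts to $\calG(L)$. So it suffices to show that $x,y\in\calG(L)$ are linked if their images are linked, say by $z'\in\calG'(U)$ and $a,b\in U(L)$. We may assume that $U$ is affine.

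The gerbe $\calH=U\times_{\calG'}\calG$ over $U$ is banded by a locally constant \'etale sheaf $\mathscr B$ of $\F_p$-vector spaces. We have the Artin--Schreier sequence
\[
0\lto\mathscr B\lto\mathscr E\lto\mathscr E\lto0,
\]
where $\mathscr E=\mathscr B\otimes_{\F_p}\scrO_U$ is a vector bundle. As $U$ is affine, $H^2(U,\mathscr B)=0$, so $\calH$ has a section. Moreover, $H^1(U,\mathscr B)\to H^1(\{a,b\},\mathscr B)$ is surjective, because these groups are quotients of $H^0(U,\mathscr E)$ and $H^0(\{a,b\},\mathscr E)$ respectively. Twisting by a $\mathscr B$-torsor, we therefore obtain a section of $\calH$ whose values at $a$ and $b$ are those defined by $x$ and $y$.
\end{proof}

\subsection{Tame points and semistable reduction}

Let $m$ be prime to $p$, and let $\chi:\Gamma\to\mu_m$ be the Kummer character of $t$. Let
\[
1\lto G\lto\overline E\xrightarrow{~\pi~}\mu_m\lto1
\]
be an extension of finite groups, and let $\calG$ be the gerbe given by $E=\overline E\times_{\mu_m}\Gamma$. A section of $E\to\Gamma$ is a homomorphism $\sigma:\Gamma\to\overline E$ with $\pi\sigma=\chi$. An object of $\calG$ over an $L$-scheme is an $\overline E$-torsor together with a function $w$ on it such that $w^m=t$ and $g(w)=\pi(g)w$ for all $g\in\overline E$.

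If $\sigma(P)=1$, then $\sigma(\Gamma)$ is abelian. Since $\overline E=G\,\sigma(\Gamma)$, every $\overline E$-conjugate of $\sigma$ is then a $G$-conjugate. Thus such an object of $\calG(L)$ is determined by its underlying $\overline E$-torsor.

\begin{prop}\label{prop:tame}
Let $s_0,s_1:\mu_m\to\overline E$ be homomorphic sections of $\pi$. Then $s_0\chi$ is $R$-equivalent to $s_1\chi$ or to some $\sigma:\Gamma\to\overline E$ with $\sigma(P)\neq1$.
\end{prop}

We use the following convention. Let $y$ be a point of a Galois cover of smooth curves over an algebraically closed field, whose stabilizer $I$ has order $n$ invertible in the field. The action on the cotangent line at $y$ is an isomorphism $I\simeq\mu_n$. The \textit{monodromy} at $y$ is the composite $\varprojlim\mu_{n'}\to\mu_n\simeq I$. It is the homomorphism from the tame inertia group which describes the cover over the punctured formal disk.

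\begin{proof}
We may assume that $m>1$ and, after shrinking $\overline E$ and $G$, that the images of $s_0$ and $s_1$ generate $\overline E$.

\textit{Step 1. A cover in characteristic $0$.} Let $R$ be a finite extension of the ring of Witt vectors $W(k)$, with fraction field $M$. We enlarge $R$ whenever necessary, and we identify the roots of unity of order prime to $p$ in $R$ and in $k$. By Riemann's existence theorem, the geometric fundamental group of $\PP^1_M\setminus\{0,1,\infty\}$ is free profinite on inertia generators $\gamma_0$ and $\gamma_\infty$, which correspond to the same generator $\zeta$ of $\widehat\Z(1)$. Sending them to $s_0(\zeta)$ and $s_1(\zeta)^{-1}$, we obtain a geometrically connected Galois cover $Y\to\PP^1_M$ with group $\overline E$. Its monodromies over $0$ and $\infty$ are conjugate to $s_0$ and to $\zeta\mapsto s_1(\zeta)^{-1}$. Let $u$ be the coordinate on $\PP^1_M$. The cover $Y/G$ is the Kummer cover, so there is a function $w$ on $Y$ with $w^m=u$ and $g(w)=\pi(g)w$.

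\textit{Step 2. Its reduction.} Take the stable model of $Y$, marked by the points over $0$, $1$ and $\infty$. After a ramified extension of $R$, insert a projective line at the midpoint of each node. We obtain a semistable model $\mathscr Y$ with an action of $\overline E$, such that the marked points specialize to distinct smooth points, and no element of $\overline E$ interchanges the two branches at a node. The quotient $\mathscr X=\mathscr Y/\overline E$ is a semistable model of $\PP^1_M$, and smooth points map to smooth points (cf.~\cite[Appendice]{ra90}\cite[Proposition 10.3.48]{liu02}). Since no branches are interchanged, nodes map to nodes, and the two branches map to different branches.

The special fiber of $\mathscr X$ is a tree of projective lines. Let $X_1,\dots,X_r$ be the chain of components leading from the specialization $x_0$ of $0$ to the specialization $x_r$ of $\infty$, and let $x_i=X_i\cap X_{i+1}$ for $0<i<r$. Contracting all components other than $X_i$ gives a smooth model in which $0$ and $\infty$ are disjoint sections. Hence, for suitable $b_i\in M^\times$, the function $u/b_i^m$ reduces to a coordinate $u_i$ on $X_i$ with its zero at $x_{i-1}$ and its pole at $x_i$. Lift the chain to components $Y_1,\dots,Y_r$ of $\mathscr Y_k$ and points $y_0,\dots,y_r$, with $y_{i-1},y_i\in Y_i$. The curves $Y_i$ are smooth. Let $I_i\subseteq\overline E$ be the stabilizer of $y_i$.

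The points $y_0$ and $y_r$ are the specializations of unique marked points. They therefore have the same stabilizers as these points, of order $m$, and the same characters on the cotangent lines.

Now let $0<i<r$. The group $I_i$ acts faithfully on the completed local ring $R[[z,z']]/(zz'-c)$ at $y_i$, where $c\in R$ is nonzero. It preserves the branches, so each of its elements multiplies $z$ and $z'$ by mutually inverse units. Hence the characters of $I_i$ on the cotangent lines of $Y_i$ and $Y_{i+1}$ are inverse to each other. If $p\nmid\#I_i$, they are faithful, since an $R$-automorphism of order prime to $p$ which is trivial on the cotangent space of the special fiber is the identity.

\textit{Step 3. A link from each component.} Let $1\le i\le r$, and suppose that $p\nmid\#I_{i-1}$. Let $D_i$ be the stabilizer of $Y_i$; it contains $I_{i-1}$ and $I_i$. An element of $D_i$ acting trivially on $Y_i$ lies in $I_{i-1}$ and acts trivially on the cotangent line at $y_{i-1}$, so it is the identity. Therefore $\mathscr Y\to\mathscr X$ is \'etale at the generic point of $Y_i$, and $Y_i\to X_i$ is a Galois cover with group $D_i$. The function $w/b_i$ reduces to a function $w_i$ on $Y_i$ with $w_i^m=u_i$ and $g(w_i)=\pi(g)w_i$ for $g\in D_i$.

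Restrict this cover to its \'etale locus in $X_i\setminus\{x_{i-1},x_i\}$, and induce it to an $\overline E$-torsor. Pull it back along
\[
u_i=t\lambda^m,
\]
where $\lambda$ is the coordinate on $\PP^1_L$. Together with the function $w_i/\lambda$, this defines an object of $\calG(U)$ for an open subscheme $U\subseteq\PP^1_L$. The subscheme $U$ contains $\lambda=t^j$ for all $j\in\Z$, because $t^{1+mj}\notin k$. Put $n=mp\cdot\#\overline E$, and let $\sigma_i$ and $\sigma_i'$ be the values at $\lambda=1$ and $\lambda=t^{-n/m}$. They are linked.

The first one is the pullback along $u_i=t$, so it is given by the monodromy of $Y_i$ at $y_{i-1}$. The second one is the pullback along $1/u_i=t^{n-1}$, which is a tame extension of $k((1/u_i))$. If $p\mid\#I_i$, it follows that $\sigma_i'(P)\neq1$. If $p\nmid\#I_i$, then $\sigma'_i$ is given by the $(n-1)$th power of the monodromy of $Y_i$ at $y_i$. This is the inverse of that monodromy, as $\#I_i$ divides $n$.

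\textit{Step 4. Conclusion.} By Steps 1 and 2, we have $\sigma_1\simeq s_0\chi$. If $0<i<r$ and $p$ divides neither $\#I_{i-1}$ nor $\#I_i$, then $\sigma_i'\simeq\sigma_{i+1}$, because the two monodromies at the node $y_i$ are inverse to each other. If some $I_i$ has order divisible by $p$, take the first such $i$. Then $s_0\chi$ is $R$-equivalent to $\sigma_i'$, and $\sigma_i'(P)\neq1$. Otherwise $s_0\chi$ is $R$-equivalent to $\sigma'_r\simeq s_1\chi$.
\end{proof}

\subsection{Triviality of $R$-equivalence}\label{subsec:Rtrivial}

\begin{thm}\label{thm:R}
Every finite \'etale gerbe over $k((t))$ is $R$-trivial.
\end{thm}

\begin{proof}
We use the notation (\ref{eq:ext}) and argue by induction on $\#G$. Call a section \textit{special} if its image normalizes a nontrivial $p$-subgroup of $G$.

\textit{(a) All special sections are $R$-equivalent.} Let $B\neq1$ be a $p$-subgroup of $G$ whose normalizer $N_E(B)$ surjects onto $\Gamma$. The group $N_G(B)/B$ is smaller than $G$. By induction and Lemma \ref{lem:p-kernel}, all sections with image in $N_E(B)$ are $R$-equivalent. If $B$ is not a Sylow subgroup of $G$, then a Sylow $p$-subgroup $B'$ of $N_G(B)$ strictly contains $B$. By the Frattini argument, $N_E(B)\cap N_E(B')$ surjects onto $\Gamma$. Since $\Gamma$ is projective, some section normalizes both $B$ and $B'$. Repeating this, we see that every special section is $R$-equivalent to one which normalizes a Sylow $p$-subgroup of $G$. These subgroups are conjugate under $G$, which proves (a).

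\textit{(b) If two sections $\sigma$ and $\sigma'$ agree on $P$, then $\sigma$ is $R$-equivalent to $\sigma'$ or to a special section.} Let $Z$ be the centralizer of $\sigma(P)$ in $G$. The group $\Gamma$ acts on $Z$ through $\sigma$, and $P$ acts trivially. For $\gamma\in\Gamma$, the elements $\sigma(\gamma)$ and $\sigma'(\gamma)$ induce the same automorphism of $\sigma(P)$. Hence $\sigma'=c\cdot\sigma$ for a cocycle $c:\Gamma\to Z$, which is trivial on $P$. Both the action and the cocycle factor through $\mu_m$ for some $m$ prime to $p$. Put $\overline E=Z\rtimes\mu_m$. Then
\[
\overline E\times_{\mu_m}\Gamma=Z\,\sigma(\Gamma)\subseteq E,
\]
and $\sigma$ and $\sigma'$ come from two sections of $\overline E\to\mu_m$. If $\tau:\Gamma\to\overline E$ lifts $\chi$ and $\tau(P)\neq1$, then $\tau(P)$ is a nontrivial $p$-subgroup of $Z$ normalized by $\tau(\Gamma)$. So the corresponding section of $E$ is special. Thus (b) follows from Proposition \ref{prop:tame}.

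Suppose that $p\nmid\#G$, and let $\sigma$ and $\sigma'$ be sections. Then $\sigma(P)$ and $\sigma'(P)$ are Sylow pro-$p$ subgroups of $G\,\sigma(P)$. After conjugating $\sigma'$ by an element of $G$, we may assume that they coincide, and then $\sigma=\sigma'$ on $P$. There are no special sections, so $\sigma$ and $\sigma'$ are $R$-equivalent by (b).

Suppose that $p\mid\#G$. Let $\sigma$ be a section and $Z$ as in (b). As $Z$ is the fixed point set of a pro-$p$ group acting on $G$, its order is divisible by $p$. Let $B$ be a Sylow $p$-subgroup of $Z$. By the Frattini argument, the normalizer of $B$ in $Z\rtimes(\Gamma/P)$ surjects onto the projective group $\Gamma/P$. A section of this surjection gives a special section $\sigma'$ of $E$ which agrees with $\sigma$ on $P$. By (b), $\sigma$ is $R$-equivalent to a special section, and we conclude by (a).
\end{proof}

\subsection{Patching}

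We return to the field $K$. The next proposition changes a global point at one place without changing it at finitely many others.

\begin{prop}\label{prop:patching}
Let $\calG$ be a finite \'etale gerbe over $K$, let $S$ be a finite set of places, and let $v\in S$. Let $x\in\calG(K)$, and let $y\in\calG(K_v)$ be linked to $x_{K_v}$. Then there is $\widetilde x\in\calG(K)$ such that $\widetilde x_{K_v}\simeq y$ and $\widetilde x_{K_w}\simeq x_{K_w}$ for all $w\in S\setminus\{v\}$.
\end{prop}

\begin{proof}
We identify $\calG$ with $\cB G$, where $G=\underline{\mathrm{Aut}}(x)$, so that $x$ is the trivial torsor. For $w\in S$, let $t_w$ be a uniformizer at $w$, and put $t=t_v$. By assumption, there is a $G$-torsor $Z$ over an open subscheme $U\subseteq\PP^1_{K_v}$, with coordinate $\lambda$, whose fiber at $\lambda=0$ is $y$ and whose fiber at $\lambda=\infty$ is trivial. The finite \'etale $U$-scheme $\underline{\mathrm{Isom}}(Z,y_U)$ has a $K_v$-point over $\lambda=0$. By the inverse function theorem, it has a section given by power series over $K_v$ which converge on a disk $|\lambda|\le|t|^n$. Therefore
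\begin{equation}\label{eq:disk}
Z_\lambda\simeq y_\Omega\quad\text{for every complete valued extension $\Omega/K_v$ and all $\lambda\in\Omega$ with $|\lambda|\le|t|^n$.}
\end{equation}

\textit{Step 1. A solution after extension of constants.} Let $k_1=k((\varpi))$, and let $K_1=k_1(C)$ be the function field of $C\times_k\Spec k[[\varpi]]$. Consider the overfields
\[
\Omega_1=\Frac k[[t,\varpi]],\qquad\Omega_2=\Frac\bigl(\scrO(C\setminus\{v\})[[\varpi]]\bigr),\qquad\Omega_0=K_v((\varpi))
\]
of $K_1$. By field patching, two $G$-torsors over $\Omega_1$ and $\Omega_2$ which become isomorphic over $\Omega_0$ are induced by a common $G$-torsor over $K_1$ (cf.~\cite[Theorem 6.4]{hh10} and \cite[Theorem 2.3]{hhk15}).

The element $\lambda=t^n/\varpi$ of $\Omega_1$ is transcendental over $K_v$, so it is a point of $U(\Omega_1)$, and we get a torsor $Z_\lambda$ over $\Omega_1$. Over $\Omega_0$, this point extends to a $K_v[[\varpi]]$-point of $U$ which reduces to $\infty$. So $Z_\lambda$ is trivial over $\Omega_0$ by Hensel's lemma. Patching $Z_\lambda$ with the trivial torsor over $\Omega_2$, we obtain a $G$-torsor $Z_1$ over $K_1$.

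The completion of $K_1$ at $w\in S$ is $K_{1,w}=k_1((t_w))$. If $w\neq v$, it contains $\Omega_2$, so $Z_1$ is trivial over it. The field $K_{1,v}$ contains $\Omega_1$, and $|t^n/\varpi|=|t|^n$ in it. So $Z_1\simeq y$ over $K_{1,v}$ by (\ref{eq:disk}).

\textit{Step 2. Specialization.} Embed $G$ in some $\GL_d$, and embed the affine variety $X=\GL_d/G$ in some $\A^l_K$. For $w\in S$, choose $\xi_w=(\xi_{w,j})\in X(K_w)$ representing $y$ if $w=v$, and the trivial torsor otherwise. Since $\calG(K_w)$ is discrete, there is an integer $e$ such that every point of $X(K_w)$ congruent to $\xi_w$ modulo $t_w^e$ represents the same torsor.

Choose $\xi\in X(K_1)$ representing $Z_1$. By Step 1, the points $\xi$ and $\xi_w$ lie in the same $\GL_d(K_{1,w})$-orbit. By weak approximation for $\GL_d$ over $K_1$, we may assume that $\xi\equiv\xi_w$ modulo $t_w^e$ for all $w\in S$. Write $\xi=(f_1/f_0,\dots,f_l/f_0)$ with $f_j\in k_1\otimes_kV$, where $V\subset K$ is a finite dimensional $k$-subspace, and put $n_w=\ord_w(f_0)$. Consider the conditions
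\[
\ord_w(f_0)=n_w,\qquad(f_j/f_0)_j\in X,\qquad\ord_w(f_j-\xi_{w,j}f_0)\ge n_w+e\qquad(w\in S,\ 1\le j\le l).
\]
They amount to finitely many polynomial equations and inequations over $k$ in the coordinates of the $f_j$ with respect to a basis of $V$. This system has a solution in $k_1$, hence one in $k$ by the Nullstellensatz. The resulting point of $X(K)$ represents the required torsor $\widetilde x$.
\end{proof}

\begin{thm}\label{thm:etale}
Every finite \'etale gerbe $\calG$ over $K$ satisfies (WA).
\end{thm}

\begin{proof}
Since $\Gal(K)$ is projective, there is an object $x\in\calG(K)$. Let $y_v\in\calG(K_v)$ for $v\in S$ be given. By Theorem \ref{thm:R}, each $x_{K_v}$ is joined to $y_v$ by a finite chain of links. We apply Proposition \ref{prop:patching} once for each link, treating the places of $S$ one after another.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

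\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be the group of $\calG$, and consider the smooth morphism $\calG\to\calG\rig G^0$ of (\ref{eq:rig}). Its target is a finite \'etale gerbe, which satisfies (WA) by Theorem \ref{thm:etale}. Its fibers over $K$-points are connected affine gerbes, which satisfy (WA) by Theorem \ref{thm:connected}. The theorem follows from Lemma \ref{lem:fib}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homog}]
If $X$ is a homogeneous space of $H$, then $[X/H]$ is an affine gerbe over $K$. The morphism $X\to[X/H]$ is smooth, and its fibers over $K$-points are $H$-torsors. We conclude by Theorem \ref{thm:main} and Lemmas \ref{lem:groups} and \ref{lem:fib}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:grunwald}]
Apply Theorem \ref{thm:main} to $\cB G$. If $G$ is smooth, the target of (\ref{eq:grunwald}) is discrete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:EP}]
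The homomorphism $\overline\phi$ is trivial on $\Gal(K_w)$ for all but finitely many places $w$, and every finite cyclic group is a quotient of $\Gal(K_w)$. For each $g\in G'$, we add to $S$ a new place $w$ of this kind, with a homomorphism $\phi_w$ whose image is $\langle g\rangle$.

The extension $G\times_{G''}\Gal(K)$ of $\Gal(K)$ by $G'$ defines a finite \'etale gerbe over $K$. Its points over $K$ and over the $K_v$ correspond to the global and local liftings of $\overline\phi$, up to $G'$-conjugacy. By Theorem \ref{thm:etale}, there is a lifting $\phi$ with the prescribed restrictions at all places of the enlarged set $S$. The subgroup $\operatorname{Im}(\phi)\cap G'$ meets every conjugacy class of $G'$. It is therefore equal to $G'$ by Jordan's theorem, and $\phi$ is surjective.
\end{proof}

\end{document}
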